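\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[textwidth=6.5in,textheight=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Isomorphism by effective compactness]{The isomorphism problem for
relatively hyperbolic groups, by effective compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Dahmani and Touikan which reduces
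the isomorphism problem for relatively hyperbolic groups to algorithmic
problems in the parabolic subgroups. The Bestvina--Paulin argument is made
effective: a group is rigid exactly when a certain finite system of
piecewise linear inequalities has no solution, and the same system bounds
the length of its isomorphisms.

The proof needs neither virtual torsion-freeness nor congruences separating
the torsion. In particular the isomorphism problem is solvable for all groups
that are hyperbolic relative to virtually polycyclic subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The isomorphism problem and negative curvature}

Dehn's isomorphism problem was solved for rigid torsion-free hyperbolic groups
by Sela \cite{Sel}, for toral relatively hyperbolic groups by Dahmani and
Groves \cite{DGr}, and for all hyperbolic groups by Dahmani and Guirardel
\cite{DG11}. These solutions depend on solving equations in the group. Once
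nilpotent parabolic subgroups are allowed, equations become undecidable.
Dahmani and Touikan \cite{DT} nevertheless settled the case of virtually
torsion-free groups with nilpotent parabolic subgroups. We reprove their
result in the following stronger form.

\begin{thm}\label{thm:polycyclic}
There is an algorithm that takes finite presentations of two groups, each
hyperbolic relative to virtually polycyclic subgroups, and decides whether
the groups are isomorphic.
\end{thm}

\subsection{On rigid groups}

Most of the work in \cite{DT} concerns the rigid vertex groups of a JSJ
decomposition, and three questions about them receive three different answers.
Rigidity is detected by Touikan's algorithm \cite{Tou18}, after passing to a
torsion-free subgroup of finite index. Rigid groups are compared through their
Dehn fillings, as in \cite{DG18}. The action of their automorphisms on the edge
groups is found by combining Dehn fillings with a congruence property of the
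parabolic subgroups. We answer the three questions at once (see Section
\ref{sec:setting} for terminology).

\begin{thm}\label{thm:rigid}
Consider effectively given relatively hyperbolic groups with infinite
peripheral subgroups.
\begin{enumerate}
\item There is an algorithm that stops if and only if $(G,\calP)$ is rigid.
\item Given rigid $(G,\calP)$ and $(H,\calQ)$, and solutions to the simultaneous
conjugacy problem in their peripheral subgroups, one can compute a finite set
of isomorphisms $(G,\calP)\to(H,\calQ)$ that contains every such isomorphism
up to conjugation.
\end{enumerate}
\end{thm}

Here is the idea. Longer and longer isomorphisms would converge to an action of
$G$ on an $\bbR$-tree with elementary arc stabilizers, and a rigid group has no
such action. We describe these actions by a recursively enumerable list of
closed, piecewise linear conditions on a point of a compact set. If there is no
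action, finitely many of the conditions are already contradictory, even with a
small error allowed. Linear programming finds them, and the inverse of the error
bounds the length of an isomorphism.

\subsection{Main results}

A \emph{marking} of a group is a finite list of finite tuples of elements. The
\emph{marked isomorphism problem} asks for an isomorphism between two marked
groups that sends each tuple to a conjugate of its counterpart, the conjugator
depending on the tuple. For automorphisms of one group, this is the \emph{mixed
Whitehead problem}.

\begin{defn}\label{def:tame}
A class $\calC$ of finitely presented groups is \emph{tame} if the following
hold, uniformly in the presentations.
\begin{enumerate}[(T1)]
\item A finitely generated subgroup of a group in $\calC$ is in $\calC$, and a
presentation on given generators can be computed.
\item One can decide whether a group in $\calC$ is finite, and whether it is
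two-ended.
\item The marked isomorphism problem is solvable in $\calC$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $\calC$ be tame. There is an algorithm that decides whether two effectively
given relatively hyperbolic groups, with peripheral subgroups in $\calC$, are
isomorphic as groups with peripheral structure.
\end{thm}

\begin{cor}\label{cor:DT}
Let $\calC$ be a class of finitely presented residually finite groups that
satisfies \textup{(T1)}, and in which the word problem, the isomorphism problem
and the mixed Whitehead problem are uniformly solvable. Assume that, for each
group in $\calC$, one can compute a finite set meeting every conjugacy class of
torsion elements. Then one can decide whether two explicitly given relatively
hyperbolic groups, with peripheral subgroups in $\calC$, are isomorphic as
groups with peripheral structure.
\end{cor}

Corollary \ref{cor:DT} contains the main theorem of \cite{DT} (Theorem 1.6
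there). That theorem assumes in addition that the two groups are virtually
torsion-free, and that congruences effectively separate the torsion in $\calC$.

\subsection{Relation to earlier work}

No result of \cite{DT} is used. Our main external tools are the splitting
theorem for actions on $\bbR$-trees and the JSJ theory, both due to Guirardel
and Levitt, and the isomorphism theorem for hyperbolic groups. All three also
underlie the earlier proof. Dehn fillings remain only as the reason why the word
problem is solvable in Corollary \ref{cor:DT} and Theorem \ref{thm:polycyclic}.

Several ideas are borrowed. The limiting argument is that of Bestvina and Paulin
\cite{Bes,Pau}, used in cusped spaces as in \cite{DG18,GL15}. Compactness of
spaces of tree actions goes back to Culler and Morgan \cite{CM}, and certifying
the emptiness of a compact set is a standard device of computable analysis. What
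appears to be new is their combination in Section \ref{sec:rigid}. Comparing two
finite lists of homomorphisms is Sela's idea. Reaching the JSJ decomposition by
collapsing a maximal splitting comes from \cite{DGr,DG11}; we simplify this
step by trying all collapses, so that orbifold pieces never have to be
recognized. The role of the mixed Whitehead problem was identified in \cite{DT},
and the use of slide moves follows \cite[\S7]{DG11}.

\subsection{Organization}

Section \ref{sec:setting} sets up the cusped space and treats conjugacy of
tuples. Theorem \ref{thm:rigid} is proved in Section \ref{sec:rigid}. In Section
\ref{sec:splittings} we compute a finite list of splittings that contains the
canonical one. Section \ref{sec:solving} proves Theorem \ref{thm:main} and
Corollary \ref{cor:DT}, and Section \ref{sec:poly} deduces Theorem
\ref{thm:polycyclic}.

\section{Setting}\label{sec:setting}

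\subsection{Relatively hyperbolic groups}

A peripheral structure $\calP$ on $G$ consists of the conjugates of finitely
generated subgroups $P_1,\dots,P_n$. An isomorphism $(G,\calP)\to(H,\calQ)$ is
one that maps $\calP$ onto $\calQ$. A relatively hyperbolic pair $(G,\calP)$ is
\emph{explicitly given} by a finite presentation of $G$ and generators of the
$P_i$. It is \emph{effectively given} if a solution to the word problem of $G$ is
supplied as well. Until Section \ref{sec:end}, peripheral subgroups are infinite.

A subgroup is \emph{elementary} if it is finite, two-ended or parabolic. Recall
that $\calP$ is almost malnormal, that an infinite elementary subgroup lies in a
unique maximal one, and that a non-elementary subgroup contains two independent
loxodromic elements. Relative hyperbolicity persists if one removes virtually
cyclic groups from $\calP$, or adds finitely many conjugacy classes of
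non-parabolic maximal two-ended subgroups \cite{Osi06a,Osi06b}.

Trees are simplicial, with actions that have no inversions and finitely many
orbits of edges. A \emph{$(G,\calP)$-tree} is a $G$-tree in which the groups of
$\calP$ are elliptic. It is \emph{elementary} if its edge stabilizers are. The pair
$(G,\calP)$ is \emph{rigid} if $G$ is non-elementary and fixes a vertex in every
elementary $(G,\calP)$-tree. It is \emph{one-ended} if $G$ is infinite and fixes a
vertex in every $(G,\calP)$-tree with finite edge stabilizers.

\begin{thm}[{\cite[\S9]{GL15}}]\label{thm:rips}
Let $(G,\calP)$ be relatively hyperbolic. If $G$ acts on an $\bbR$-tree with no
global fixed point, with elliptic peripheral subgroups and with elementary arc
stabilizers, then some elementary $(G,\calP)$-tree has no fixed vertex.
\end{thm}

\begin{thm}[{\cite[Theorem 2]{DG13}}]\label{thm:present}
There is an algorithm that, given a finite presentation of $G$, a solution to its
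word problem and finite subsets $S_1,\dots,S_n$, stops if and only if $G$ is
hyperbolic relative to the groups $\bk{S_i}$. It then outputs finite
presentations of these groups.
\end{thm}

\begin{thm}[{\cite[Theorem 4]{DG11}}]\label{thm:hyp}
The marked isomorphism problem is solvable for hyperbolic groups.
\end{thm}

Note that (T3) solves the simultaneous conjugacy problem: add one generating tuple
to both markings. Virtually cyclic groups form a tame class, by coset enumeration
and Theorem \ref{thm:hyp}. We allow them alongside the groups of $\calC$.

\subsection{The cusped space}

For a finite set or tuple $A$ of isometries, put $|A|_x=\max_{a\in A}d(x,ax)$. A
geodesic space is $\delta$-hyperbolic if
\[
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta
\]
for all points. We fix an absolute integer $c\ge2$ for which the following standard
facts hold in every such space, trees ($\delta=0$) included; see
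\cite{CDP,Del,Pau}.
\begin{enumerate}[(H1)]
\item If $z\in[x,y]$, then $|A|_z\le\max\{|A|_x,|A|_y\}+c\delta$.
\item If $d(x_{k-1},x_{k+1})\ge\max\{d(x_{k-1},x_k),d(x_k,x_{k+1})\}+2\delta+\eta$
for some $\eta>0$ and all $k$, then $d(x_j,x_k)\ge\eta|j-k|$. In particular
$d(x,g^2x)\le d(x,gx)+2\delta$ unless $g$ is loxodromic.
\item If $g$ and $h$ move $x$ and $y$ by at most $\mu$, and
$d(x,y)>c(\mu+\delta)$, then $[g,h]$ moves each point of the middle tenth of
$[x,y]$ by at most $c\delta$.
\end{enumerate}
The reason for (H3) is that, away from the ends of $[x,y]$, each of $g,h$ acts as a
translation of amplitude at most $\mu$, up to an error $O(\delta)$.

Let $(G,\calP)$ be effectively given. Take a finite generating set $S$ of $G$ that
contains generating sets $S_i$ of the $P_i$. The \emph{cusped space} $X$ of \cite{GM}
is the Cayley graph with a horoball attached over each coset $gP_i$. The horoball
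has vertex set $gP_i\times\bbN$, with $(h,0)=h$. It has vertical edges from $(h,r)$
to $(h,r+1)$, and an edge from $(h,r)$ to $(h',r)$ when $r\ge1$ and
$0<d_{S_i}(h,h')\le2^r$. We say that $(h,r)$ has \emph{depth} $r$ and lies above $h$.
The graph $X$ is locally finite and hyperbolic, and its balls are computable. Since a
path between two horoballs passes through depth $0$,
\begin{equation}\label{eq:deep}
\text{if $A$ moves a vertex above $gP_i$ by less than its depth, then }
A\subset gP_ig^{-1}.
\end{equation}

An integer hyperbolicity constant $\delta\ge1$ is computable, by the following
argument, which also appears in \cite{DT}. The graph $X$ becomes simply connected
when one fills the loops of length at most $\ell$, where $\ell\ge5$ bounds the
lengths of the relators \cite[\S3]{GM}. By the local-to-global theorem
\cite[Theorem A.1]{Cou}, if $r\ge\ell$ and all balls of radius $10^8r$ are
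$r$-hyperbolic, then $X$ is $300r$-hyperbolic. Combinatorial horoballs are uniformly
hyperbolic, so for large $r$ this has to be checked only near one orbit, that is, in
one computable ball. We increase $r$ until the check succeeds.

Call $(a,b)\in G^2$ a \emph{Schottky pair} if
\[
d(s,t)>\max\{d(1,s),d(1,t)\}+2\delta
\]
for any two distinct letters $s,t\in\{a^{\pm1},b^{\pm1}\}$. This is a decidable
condition. By (H2), $\bk{a,b}$ is then free of rank two and its non-trivial elements
are loxodromic, so it meets each elementary subgroup in a cyclic group. Large powers
of independent loxodromic elements form a Schottky pair. Hence \emph{a subgroup is
non-elementary if and only if it contains a Schottky pair}.

\subsection{Conjugacy of tuples}

The next lemma adapts the usual treatment of the conjugacy problem; compare \cite{Bum}.

\begin{lem}\label{lem:conj}
Let $(G,\calP)$ be effectively given, with a solution to the simultaneous conjugacy
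problem in each $P_i$. Let $a$ be a tuple in $G$.
\begin{enumerate}
\item One can decide whether $a$ is conjugate to a given tuple $a'$.
\item The conjugates of $a$ that lie in $P_i$ form finitely many $P_i$-conjugacy
classes, and representatives can be computed.
\end{enumerate}
\end{lem}

\begin{proof}
First, membership in $P_i$ is decidable. Let $x_r$ be the vertex of depth $r$ above $1$
in the horoball over $P_i$. An element $g\in P_i$ moves $x_r$ by at most $1$ for large
$r$, so by (H1) it moves every $x_r$ by at most $d(1,g)+c\delta$. Take
$r=d(1,g)+c\delta+1$. By \eqref{eq:deep}, $g\in P_i$ if and only if $d(x_r,gx_r)<r$.

(1) Let $R=\max\{1,|a|_1,|a'|_1\}+c\delta+1$. Let $B$ be the finite set of tuples $b$,
of the same size as $a$, with $|b|_1\le3R$. Join two tuples of $B$ if they are
conjugate by some $g$ with $d(1,g)\le2R+1$, or if they lie in the same $P_i$ and are
conjugate in $P_i$. This graph is computable. We show that if $a'=g^{-1}ag$, then $a$
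and $a'$ lie in the same component.

By (H1), $a$ moves each vertex of $[1,g]$ by less than $R$. Let $y_0,\dots,y_k$ be the
successive vertices of depth at most $R$ on this geodesic, and let $y_j$ lie above
$g_j$. Then $a_j=g_j^{-1}ag_j$ is in $B$. If $y_j$ and $y_{j+1}$ are adjacent, then
$d(g_j,g_{j+1})\le2R+1$. Otherwise both have depth $R$ in one horoball, over $g_jP_i$
say. Then $g_j^{-1}g_{j+1}\in P_i$, and $a_j\subset P_i$ by \eqref{eq:deep}. In both
cases $a_j$ is joined to $a_{j+1}$.

(2) Define $B$ with $a'=a$. If $g^{-1}ag\subset P_i$, then $a$ moves some deep vertex $y$
above $gP_i$ by at most $1$. The geodesic $[1,y]$ contains some $g'\in gP_i$, and
$g'^{-1}ag'\in B$ by (H1). So we may take the tuples of $B$ that lie in $P_i$ and are
conjugate to $a$.
\end{proof}

\section{Rigid groups and linear inequalities}\label{sec:rigid}

\subsection{Almost fixed segments}

The condition on arc stabilizers in Theorem \ref{thm:rips} has to be replaced by a
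closed one. The following estimate does this.

\begin{lem}\label{lem:segment}
Let the free group $F$ with basis $a,b$ act on a space $Y$. For $x,y\in Y$ put
$\lambda=|a,b|_x+|a,b|_y$.
\begin{enumerate}
\item If $Y$ is a tree with cyclic edge stabilizers, then $d(x,y)\le2c\lambda$.
\item Let $Y$ be the cusped space of $(H,\calQ)$, and let $F\le H$ have no non-trivial
parabolic element. Then $d(x,y)\le K(\lambda+\delta)$, for an integer $K\ge2c$ that is
computable from $(H,\calQ)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise, by (H3), the non-commuting elements $[a,b]$ and $[a,b^2]$ fix a common edge.

(2) Let $N$ be the number of $h\in H$ with $d(1,h)\le3c\delta+3$, and let $K=cN$. Suppose
that $d(x,y)>K(\lambda+\delta)$. Apply (H3) with $\mu=N\lambda$. The $N+1$ distinct elements
$[a,b^k]$, $0\le k\le N$, move a vertex $z$ nearest to the midpoint of $[x,y]$ by at most
$c\delta+1$. As $[a,b]$ is not parabolic, $z$ has depth at most $c\delta+1$ by
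\eqref{eq:deep}. So these elements move the point of $H$ below $z$ by at most $3c\delta+3$.
This contradicts the definition of $N$.
\end{proof}

\subsection{The system}

Let $(G,\calP)$ be effectively given and non-elementary, with generating set $S$. Let
$\Omega$ be the set of formal expressions built from the elements of $G$ with a binary
symbol $m$, to be read as ``midpoint''. The group $G$ acts freely on $\Omega$ by left
multiplication and the rule $g\,m(x,y)=m(gx,gy)$.

Fix an integer $K\ge2c$. Our real unknowns are $\eps$ and the numbers $\rho(x,y)$ for
$x,y\in\Omega$. In the following conditions, displacements are measured with $\rho$, and
$x,y,z,w$ range over $\Omega$.
\begin{enumerate}[(S1)]
\item $\rho$ is a $G$-invariant pseudometric, and
$\rho(x,m(x,y))=\rho(m(x,y),y)=\frac12\rho(x,y)$.
\item $\rho(x,y)+\rho(z,w)\le\max\{\rho(x,z)+\rho(y,w),\,\rho(x,w)+\rho(y,z)\}+\eps$.
\item $|S|_1\le2$ and $|S|_x\ge1$.
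\item $\rho(1,p^2)\le\rho(1,p)+\eps$ for all $p\in P_1\cup\dots\cup P_n$.
\item $\rho(x,y)\le K(|a,b|_x+|a,b|_y)+\eps$ for all Schottky pairs $(a,b)$.
\end{enumerate}
This is a recursively enumerable list of conditions. Each is a finite combination, by
``and'' and ``or'', of non-strict linear inequalities with rational coefficients. Let
$\Sigma_k$ consist of the first $k$ of them together with $0\le\eps\le1/k$. Whether
$\Sigma_k$ has a solution is decidable by linear programming.

Suppose that $G$ acts on a geodesic space $Y$, with $D=\inf_y|S|_y>0$. Send $1\in\Omega$
to a point $y$ with $|S|_y\le2D$. As the action on $\Omega$ is free, this extends
inductively to an equivariant map $\Omega\to Y$ that sends formal midpoints to midpoints.
Let $\rho_Y$ be the pull-back of $d/D$. It satisfies (S1) and (S3).

\begin{prop}\label{prop:system}
The pair $(G,\calP)$ is rigid if and only if some $\Sigma_k$ has no solution.
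\end{prop}

\begin{proof}
Let $Y$ be an elementary $(G,\calP)$-tree with no fixed vertex. Then $D>0$, and $\rho_Y$
satisfies all the conditions with $\eps=0$: (S4) holds by (H2), and (S5) by Lemma
\ref{lem:segment}(1).

Conversely, suppose that every $\Sigma_k$ has a solution. Each unknown $\rho(x,y)$ is
bounded by finitely many instances of (S1) and (S3). So a diagonal subsequence of the
solutions converges to a solution of all the conditions, with $\eps=0$. Let $Y$ be the
completion of the metric space associated to $(\Omega,\rho)$. It is connected by (S1) and
$0$-hyperbolic by (S2), so it is an $\bbR$-tree, and $G$ acts on it by isometries. The
inequalities extend to $Y$ by continuity.

By (S3), $G$ has no fixed point. A hyperbolic isometry $p$ of an $\bbR$-tree satisfies
$d(y,p^2y)>d(y,py)$ at every point. So by (S4) every element of $P_i$ is elliptic, and
hence so is the finitely generated group $P_i$. By (S5), no Schottky pair fixes two
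distinct points, so arc stabilizers are elementary. By Theorem \ref{thm:rips}, $(G,\calP)$
is not rigid.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

For (1), search for a Schottky pair, and then for an unsolvable $\Sigma_k$ with $K=2c$.

For (2), let $Y$ be the cusped space of $(H,\calQ)$, with constant $\delta$, and let $K$ be
given by Lemma \ref{lem:segment}(2). Find $k$ such that the system $\Sigma_k$ of $(G,\calP)$,
with this $K$, has no solution.

Let $\phi:(G,\calP)\to(H,\calQ)$ be an isomorphism. It makes $G$ act on $Y$; put
$D=\inf_y|\phi(S)|_y$. If $D>0$, then $\rho_Y$ satisfies all the conditions with
$\eps=K\delta/D$. Indeed (S2) is hyperbolicity, (S4) follows from (H2), and (S5) is Lemma
\ref{lem:segment}(2). Therefore
\[
D<kK\delta .
\]
So $\phi(S)$ moves some vertex by at most $R=kK\delta+1$. Since $H$ is not parabolic, that
vertex has depth at most $R$, by \eqref{eq:deep}. After a conjugation, $|\phi(S)|_1\le3R$.

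List the finitely many homomorphisms $\phi:G\to H$ with $|\phi(S)|_1\le3R$. Using Lemma
\ref{lem:conj}(2), keep those that send each $P_i$ into a peripheral subgroup. Make the
analogous list of homomorphisms $\psi:H\to G$. Using Lemma \ref{lem:conj}(1), output those
$\phi$ for which some $\psi$ makes both $\psi\phi$ and $\phi\psi$ inner. Such a $\phi$ is
bijective, and it maps $\calP$ onto $\calQ$ because no peripheral subgroup properly
contains another. Every isomorphism of pairs is conjugate to one of these. \qed

\section{Canonical splittings}\label{sec:splittings}

\subsection{Normal trees and the JSJ decomposition}

\begin{defn}
A bipartite $G$-tree, with black and white vertices, is \emph{normal} for $(G,\calP)$ if
the following hold.
\begin{enumerate}[(N1)]
\item The stabilizers of the black vertices are pairwise distinct infinite maximal
elementary subgroups, and they include the groups of $\calP$.
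\item A black vertex whose stabilizer is not in $\calP$ has valence at least two.
\item White stabilizers are non-elementary. Edge stabilizers are infinite and finitely
generated.
\end{enumerate}
\end{defn}

In a normal tree, an infinite subgroup fixes at most one black vertex. A non-elementary
subgroup fixes at most one vertex, which is white. The group $G$ is hyperbolic relative to
the black stabilizers. By \cite[Theorem 1.3]{Bow}, a white stabilizer $G_v$ is hyperbolic
relative to the family $\calP_v$ of stabilizers of edges at $v$. A subgroup of $G_v$ is
elementary for $\calP_v$ exactly when it is for $\calP$. We call $v$ \emph{rigid} if
$(G_v,\calP_v)$ is rigid, and we call a normal tree \emph{complete} if all its white
vertices are rigid.

A tree \emph{dominates} another if its vertex stabilizers are elliptic in the other. A
subgroup is \emph{universally elliptic} if it is elliptic in every elementary
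$(G,\calP)$-tree.

\begin{thm}[{\cite[Theorem 9.18, Corollary 9.20]{GL17}, \cite[\S3]{GL15}}]\label{thm:jsj}
A one-ended pair $(G,\calP)$ has a normal tree $J$ with the following properties.
\begin{enumerate}[\upshape(J1)]
\item An isomorphism of pairs induces an equivariant isomorphism of their trees $J$.
\item The edge stabilizers of $J$ are universally elliptic, and $J$ dominates every
elementary $(G,\calP)$-tree with this property.
\item The edge stabilizers of a minimal elementary $(G,\calP)$-tree are elliptic in $J$.
\item A white stabilizer $G_v$ is universally elliptic, or else it is \emph{QH}: it acts
properly and cocompactly on a convex subset of $\mathbb H^2$ bounded by geodesic lines, and
$\calP_v$ consists of the stabilizers of the boundary lines.
\end{enumerate}
\end{thm}

Here $J$ is the tree of cylinders of the JSJ deformation space, with a black leaf added for
each group of $\calP$ that is not already a vertex stabilizer. Property (J3) is a consequence
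of compatibility. In (J4), every boundary line corresponds to an edge because $(G,\calP)$ is
one-ended \cite[Lemma 5.7]{GL17}.

\subsection{Complete trees}

The second half of the next proof is a variant of the Shenitzer--Swarup lemma (compare
\cite{Wil,Tou15}). It uses the skeleton of a transverse covering, as in \cite{Gui}.

\begin{prop}\label{prop:complete}
The pair $(G,\calP)$ has a complete tree if and only if it is one-ended.
\end{prop}

\begin{proof}
Suppose that $(G,\calP)$ is one-ended. A universally elliptic white vertex of $J$ is rigid,
since otherwise $J$ could be refined there. At a QH vertex $v$, choose a maximal family of
disjoint essential simple closed geodesics in the quotient orbifold. Their lifts cut the
convex set into regions. Equivariantly replace $v$ by the tree that has a white vertex for
each region and a black vertex for each lift. Attach each old edge to the region containing
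its boundary line.

The stabilizer of a lift fixes only $v$ in $J$. The maximal elementary subgroup containing it
is elliptic in $J$, so it also fixes only $v$, and the two groups coincide. Hence the new tree
is normal. The quotient orbifold of a region has no essential simple closed geodesic, so the
new white vertices are rigid by \cite[Corollary 5.6]{GL17}. (The finite kernel of the action on
the region acts trivially on any minimal tree.)

Conversely, let $T$ be complete, and let $U$ be a $(G,\calP)$-tree with finite edge stabilizers.
Suppose first that all black stabilizers are elliptic in $U$. Then so are the white ones, by
rigidity. An infinite group fixes at most one vertex of $U$, so the stabilizers of adjacent
vertices of $T$ fix the same vertex of $U$. Thus $G$ fixes it.

We rule out the other case. If a black stabilizer $G_b$ is not elliptic in $U$, then it is
two-ended, it is not in $\calP$, and it acts cocompactly on a line $L_b\subset U$. Fix an edge
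$f$ of such a line, and let $Z=\{b: f\subset L_b\}$. There are finitely many orbits of pairs
$(b,f')$ with $f'$ an edge of $L_b$, and $G_f$ is finite, so $Z$ is finite. Let $b\in Z$ be an
extremal vertex of the subtree of $T$ spanned by $Z$. By (N2), $b$ has a neighbour $v$ outside
this subtree. Then $b$ is the only neighbour of $v$ in $Z$.

Let $U'$ be the $G_v$-tree obtained from $U$ by collapsing all edges outside $G_vf$. For
$g\in G_v$, the edge $gf$ lies in $L_{b'}$ for exactly one neighbour $b'$ of $v$, namely $gb$.
So the images in $U'$ of the lines $L_{gb}$ are lines that cover $U'$, and two of them meet in
at most a vertex. The incidence graph between these lines and the vertices of $U'$ is therefore
a $G_v$-tree $W$.

The stabilizer in $G_v$ of a line is the two-ended group $G_v\cap G_{gb}$, which acts
cocompactly on it. Hence $W$ has finite edge stabilizers, and $G_v$ fixes neither a line nor a
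vertex of $U'$. Each group $G_v\cap G_{b'}$ of $\calP_v$ is elliptic in $W$. Indeed, if
$b'\in G_vb$, it fixes a line. If not, then $G_{b'}$ is elliptic in $U$ or $L_{b'}$ is
collapsed, so it fixes a vertex of $U'$. This contradicts the rigidity of $v$.
\end{proof}

Let $T$ be complete. Choose an invariant set of black vertices with stabilizers not in $\calP$,
and collapse all edges at these vertices. The result is a normal tree, and only finitely many
trees arise in this way. Call a white vertex \emph{thin} if all edge stabilizers at it are
two-ended; its stabilizer is then a hyperbolic group. Call the collapse \emph{admissible} if
each white vertex is thin or has a single vertex as preimage in $T$. In an admissible collapse,
the white vertices that are not thin are rigid.

\begin{prop}\label{prop:collapse}
The tree $J$ is an admissible collapse of any complete tree $T$.
\end{prop}

\begin{proof}
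Removing the leaves of $T$ gives a minimal tree, and the removed edges have parabolic
stabilizers. So by (J3) all edge stabilizers of $T$ are elliptic in $J$. The white stabilizers
are then elliptic in $J$ by rigidity. So are the black ones, which lie in $\calP$ or contain an
edge stabilizer with finite index.

Let $T'$ be obtained by collapsing all edges at the black vertices $b$ for which $G_b$ is not a
black stabilizer of $J$. Such a $G_b$ fixes no black vertex of $J$, so it fixes a unique vertex
$x$. Let $v$ be a neighbour of $b$. Then $G_v$ also fixes $x$. Otherwise the infinite group
$G_v\cap G_b$ would fix two vertices of $J$, hence a black one, whose stabilizer would be $G_b$.
It follows that the stabilizer of each collapsed subtree is elliptic in $J$, so $T'$ dominates $J$.

Every edge stabilizer of $T'$ lies in a black stabilizer of $J$. The latter is in $\calP$ or
contains an edge stabilizer of $J$ with finite index, so it is universally elliptic. By (J2), $J$
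dominates $T'$.

Thus $T'$ and $J$ have the same white stabilizers. These determine a normal tree. Its black
stabilizers are the groups of $\calP$, and the maximal elementary subgroups that have infinite
intersection with two white stabilizers. A black and a white vertex are adjacent when their
stabilizers have infinite intersection. Hence $T'=J$.

Finally, let $x$ be a white vertex of $J$ that is not thin. It is not QH, so $G_x$ is elliptic in
$T$. The preimage of $x$ thus contains only one white vertex, and by (N2) it is reduced to that
vertex.
\end{proof}

\subsection{Computing a complete tree}

We use the standard enumeration of splittings, in the following form (compare \cite[\S3]{DT}).

\begin{lem}\label{lem:enum}
Given a finite presentation of $G$, one can enumerate the splittings of $G$ with finitely
generated edge groups, with generators for all vertex and edge groups. From finite presentations
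of the edge groups one can compute finite presentations of the vertex groups.
\end{lem}

\begin{proof}
Enumerate the finite graphs with a finitely presented group $V_v$ at each vertex, a finitely
generated free group $F_e$ at each edge, and arbitrary attaching homomorphisms. The usual
presentation of a fundamental group defines a group $\Pi$. Enumerate the isomorphisms $\Pi\to G$.
For each one, replace the $V_v$ and $F_e$ by their images in $G$. This gives a graph of groups,
and $\Pi\to G$ factors through a surjection onto its fundamental group. So it is a splitting of $G$.

Every splitting with finitely generated edge groups arises in this way: its vertex groups are
finitely generated, and finitely many of their relations suffice to present $G$.

Given relators for the edge groups, add their images to the relators of the adjacent $V_v$. This
does not change $\Pi$. The edge groups now embed in the new groups $V_v$, so these embed in
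$\Pi=G$, by Bass--Serre theory.
\end{proof}

\begin{prop}\label{prop:compute}
Let $(G,\calP)$ be effectively given, with peripheral subgroups in a tame class. There is an
algorithm that stops if and only if $(G,\calP)$ is one-ended. It then outputs the graph of groups
of a complete tree, with presentations of all vertex and edge groups.
\end{prop}

\begin{proof}
Run the following checks in parallel on the bipartite splittings given by Lemma \ref{lem:enum}.
\begin{enumerate}
\item Using Theorem \ref{thm:present}, check that $G$ is hyperbolic relative to the black vertex
groups, and present them. Check by enumeration that each $P_i$ is conjugate to one of them and that
the others are two-ended.
\item Using (T1) and (T2), present the edge groups and check that they are infinite. Check (N2) by
coset enumeration. Find a Schottky pair in each white vertex group.
\item The tree is now known to be normal. Present the white vertex groups by Lemma \ref{lem:enum},
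and check that they are rigid by Theorem \ref{thm:rigid}(1).
\end{enumerate}
All checks terminate successfully exactly for the complete trees. Proposition \ref{prop:complete}
concludes the proof.
\end{proof}

\section{Solving the isomorphism problem}\label{sec:solving}

In this section peripheral subgroups lie in a tame class. A marking is \emph{finite} if each of its
tuples generates a finite subgroup. We solve the marked isomorphism problem for pairs with finite
markings; the markings are needed to deal with finite edge groups.

\subsection{Isomorphisms of graphs of groups}\label{sec:gog}

Let $\Gamma,\Gamma'$ be splittings of $G,H$ with the same underlying graph, and with attaching maps
$i_e:G_e\to G_{t(e)}$ and $i'_e:H_e\to H_{t(e)}$. An isomorphism $\Gamma\to\Gamma'$ consists of
isomorphisms $\phi_v:G_v\to H_v$ and $\phi_e=\phi_{\bar e}:G_e\to H_e$ such that $\phi_{t(e)}\circ i_e$
and $i'_e\circ\phi_e$ are conjugate in $H_{t(e)}$. It induces an isomorphism $G\to H$ that agrees with
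each $\phi_v$ up to conjugation. Every equivariant isomorphism of Bass--Serre trees arises in this way,
for some identification of the graphs \cite{Bas}.

The map $\phi_e$ matters only up to an inner automorphism of $H_e$. Once the $\phi_e$ are fixed, the
vertices are independent of one another. The conditions on $\phi_v$ form a marked isomorphism problem,
with one tuple for each incident edge, namely the image of a generating tuple of $G_e$.

A \emph{placement} of a tuple $a$ in $\Gamma$ is a vertex $v$ together with a $G_v$-conjugacy class of
tuples of $G_v$ that are conjugate to $a$ in $G$. A tuple that generates a finite group has a placement,
which can be found by enumeration. If it fixes only one vertex of the tree, its placement is unique. An
isomorphism $\Gamma\to\Gamma'$ sends $a$ to a conjugate of $a'$ exactly when it sends a chosen placement
of $a$ to some placement of $a'$. For each placement of $a'$, this adds one tuple to one vertex problem.

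So it suffices to have finitely many candidates for the edge maps and for the placements, and to be able
to solve the vertex problems.

\subsection{The one-ended case}

\begin{prop}\label{prop:oneended}
The marked isomorphism problem is solvable for effectively given one-ended pairs with finite markings.
\end{prop}

\begin{proof}
Compute complete trees for $(G,\calP)$ and $(H,\calQ)$. By (T2) we can list their admissible collapses.
Consider all admissible collapses $\Gamma$ for $G$ and $\Gamma'$ for $H$, and all identifications of their
graphs that preserve the colours, the peripheral black vertices and the thin vertices. An isomorphism
$\Gamma\to\Gamma'$ induces an isomorphism of pairs. By (J1) and Proposition \ref{prop:collapse}, every
isomorphism of pairs arises in this way. So we may fix $\Gamma$, $\Gamma'$ and the identification, and
apply Section \ref{sec:gog}.

\emph{Edge maps.} Suppose that $G_e$ is two-ended. Then $H_e$ must be two-ended too. Each is an extension
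of $\bbZ$ or $D_\infty$ by its maximal finite normal subgroup, and this structure can be found by
enumeration. Up to conjugation there are at most two isomorphisms between the quotients. Each has finitely
many lifts, which can be listed.

If $G_e$ is not two-ended, the white end $v$ of $e$ is not thin, hence rigid on both sides. Any $\phi_v$ is
an isomorphism $(G_v,\calP_v)\to(H_v,\calQ_v)$, so it is conjugate to one on the finite list of Theorem
\ref{thm:rigid}(2). For each map on the list, find by enumeration the edge group onto a conjugate of which it
sends $G_e$. If this is $H_e$, we get a candidate for $\phi_e$. It is well defined up to an inner automorphism,
because $H_e$ is its own normalizer in $H_v$.

\emph{Placements.} Let $a,a'$ be corresponding tuples of the markings. Lemma \ref{lem:conj}(2), applied with the
black vertex groups as peripheral structure, lists their placements at black vertices. If $a$ has one, choose
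it; it must go to one of the finitely many black placements of $a'$. If $a$ has none, then $a'$ must have none.
In that case each fixes a single vertex, and each has a unique placement.

\emph{Vertex problems.} At black vertices use (T3). At thin vertices use Theorem \ref{thm:hyp}. At the other
white vertices, test the maps on the list of Theorem \ref{thm:rigid}(2) with Lemma \ref{lem:conj}(1).
\end{proof}

\subsection{The many-ended case}

A \emph{Dunwoody--Stallings decomposition} of $(G,\calP)$ is a splitting relative to $\calP$ such that the edge
groups are finite, and each vertex group is finite or one-ended relative to the groups of $\calP$ it contains. We
also require it to be reduced: an edge group equals an adjacent vertex group only if the edge is a loop. Such a
decomposition exists by accessibility \cite{Dun}. Its vertex groups are undistorted, so they are hyperbolic
relative to the groups of $\calP$ they contain \cite[Theorem 1.8]{DS}.

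Let $e,f$ be oriented edges with $t(e)=t(f)$ and $e\ne f,\bar f$. Let $j:G_e\to G_f$ be a monomorphism such that
$i_e$ is conjugate to $i_f\circ j$ in $G_{t(e)}$. \emph{Sliding} $e$ along $f$ reattaches $e$ to $t(\bar f)$ by the map
$i_{\bar f}\circ j$. This preserves the fundamental group, by an isomorphism that is a conjugation on each vertex
group. The trees of two Dunwoody--Stallings decompositions dominate each other, so they are related by slides
(\cite{For}, \cite[Proposition 7.1 and Theorem 7.2]{GL07}).

\begin{prop}\label{prop:general}
The marked isomorphism problem is solvable for effectively given pairs with finite markings.
\end{prop}

\begin{proof}
Enumerate the splittings of $G$. Search for one that is reduced, has finite edge groups, has a conjugate of each
$P_i$ in a vertex group, and whose vertex groups are finite or pass the test of Proposition \ref{prop:compute}. This
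finds a Dunwoody--Stallings decomposition $\Gamma_0$. Choose a placement in $\Gamma_0$ for each tuple of the marking.
Find likewise a decomposition $\Gamma'$ of $H$.

Slides do not change the vertex groups or the edge groups, and they carry the chosen placements along. Every attaching
map they produce has its image inside the image of an attaching map of $\Gamma_0$. So only finitely many graphs of groups
can be reached from $\Gamma_0$. All possible slides are found by Lemma \ref{lem:conj}(1) in the vertex groups, so we can
list these graphs of groups. Every isomorphism of pairs is induced by an isomorphism $\Gamma\to\Gamma'$, with $\Gamma$ on
the list, whose vertex maps preserve the peripheral structures. Conversely, any such isomorphism of graphs of groups gives
an isomorphism of pairs.

We apply Section \ref{sec:gog} to each $\Gamma$ and each identification of the graphs. The edge groups are finite, so there
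are finitely many edge maps. A tuple $a'$ of the marking of $H$ either has a unique placement, or fixes an edge at every
vertex it fixes. So its placements are represented by the first one found and by the tuples of the edge groups that are
conjugate to $a'$; Lemma \ref{lem:conj}(1) finds these. The vertex problems involve only finite markings. They are trivial
for finite vertex groups, and are solved by Proposition \ref{prop:oneended} for the others.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:DT}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Present the peripheral subgroups by Theorem \ref{thm:present}, and identify the finite ones by (T2). Remove these from the
peripheral structures, and list the elements of each representative as a tuple. Apply Proposition \ref{prop:general} to
every matching of these representatives and every ordering of their elements.
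\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DT}]
The word problem is uniformly solvable for finitely presented groups that are hyperbolic relative to residually finite
subgroups \cite[Corollary 6.6]{DG18}. Indeed, by the Dehn filling theorem \cite{Osi07,GM}, a non-trivial element survives in
a hyperbolic quotient, and such quotients can be enumerated \cite{Pap}.

It remains to see that $\calC$ is tame. For (T3), decide whether the two groups are isomorphic, find an isomorphism by
enumeration, and solve a mixed Whitehead problem. For (T2), find a finite quotient in which the non-trivial elements of the
given finite set survive. Its kernel is torsion-free. The group is finite if and only if the kernel is trivial, and two-ended
if and only if the kernel is $\bbZ$. To decide this, present the kernel, test whether its generators commute, and compute its
abelianization.
\end{proof}

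\section{Algorithmic problems in polycyclic groups}\label{sec:poly}

Virtually polycyclic groups are residually finite, and their presentations are recursively enumerable. They satisfy (T1) and
(T2), since presentations of subgroups and the Hirsch length are computable \cite{BCRS}. For (T3) we use the main results of
Segal's paper \cite{Seg}.

\begin{thm}[Segal]\label{thm:segal}
The isomorphism problem is solvable for virtually polycyclic groups. Moreover, given a presentation of such a group $W$,
elements $a_i,b_i$ and finitely generated subgroups $A_j,B_j$ (finitely many of each), one can decide whether some automorphism
of $W$ sends each $a_i$ to $b_i$ and each $A_j$ onto $B_j$.
\end{thm}

The independent conjugators of the mixed Whitehead problem can be absorbed in a wreath product.

\begin{lem}\label{lem:mwhp}
The mixed Whitehead problem is solvable for virtually polycyclic groups.
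\end{lem}

\begin{proof}
Let $(s_1,\dots,s_k)$ and $(t_1,\dots,t_k)$ be markings of a non-trivial virtually polycyclic group $P$. Form the virtually
polycyclic group $W=P^k\rtimes\bk\tau$, where $\tau$ has order $k$ and conjugates each factor $P^{(i)}$ to $P^{(i+1)}$, with
indices modulo $k$. Regard $s_i$ and $t_i$ as tuples of $P^{(i)}$. By Theorem \ref{thm:segal} we can decide whether some
automorphism $\alpha$ of $W$ preserves each $P^{(i)}$ and sends each $s_i$ to $t_i$. We claim that this happens exactly when the
mixed Whitehead problem has a solution.

Suppose that $\sigma$ is an automorphism of $P$ with $g_i\sigma(s_i)g_i^{-1}=t_i$. Let $\sigma$ act on each factor and fix $\tau$,
and compose with conjugation by $(g_1,\dots,g_k)$. This gives $\alpha$.

Conversely, let $\alpha_i$ be the restriction of $\alpha$ to $P^{(i)}=P$. The element $\alpha(\tau)$ permutes the factors as $\tau$
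does, so $\alpha(\tau)=(u_1,\dots,u_k)\tau$. Hence $\alpha_{i+1}=\ad_{u_{i+1}}\circ\alpha_i$. All the $\alpha_i$ therefore lie in one
outer class, and $\alpha_1$ sends each $s_i$ to a conjugate of $t_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polycyclic}]
By the above, the class of virtually polycyclic groups is tame. The word problem in the two given groups is solvable, as in the
proof of Corollary \ref{cor:DT}. Run the algorithm of Theorem \ref{thm:present} on all finite families of finite subsets, until it
outputs presentations that are found to be virtually polycyclic (this is \cite[Theorem 3]{DG13}). Discard the virtually cyclic
peripheral subgroups.

A virtually polycyclic subgroup contains no Schottky pair, so it is virtually cyclic or parabolic. The remaining peripheral
subgroups are thus exactly the maximal virtually polycyclic subgroups that are not virtually cyclic. Every isomorphism preserves
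them, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
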